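# Noetherian PI Hopf algebras of finite global dimension are finite over twisted algebraic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a noetherian PI Hopf algebra of finite global dimension over an algebraically closed field. We prove that $H$ is a finitely generated projective module over a Hopf subalgebra $\mathcal O(G)_J$, where $G$ is an algebraic group and $J$ is a twist supported on a finite subgroup. The twist cannot be removed. So the question of Brown and Couto, whether $H$ must be commutative-by-finite, has a negative answer, and our theorem replaces it. We deduce that iterated Hopf Ore extensions in positive characteristic are finite over central Hopf subalgebras, as Brown and Zhang asked. We also disprove Liu's conjecture on prime Hopf algebras of GK-dimension one.

## 1. Introduction

Throughout, $k$ is algebraically closed, of arbitrary characteristic unless stated otherwise.

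A Hopf algebra is *commutative-by-finite* if it is a finite module over a normal commutative Hopf subalgebra. Examples include enveloping algebras of finite-dimensional Lie algebras in positive characteristic, the standard quantum groups at roots of unity, and group algebras of finitely generated virtually abelian groups. Brown and Couto developed the theory of this class. They asked whether it contains every affine noetherian PI Hopf algebra of finite global dimension [BC, Question 3.3].

**Previous results.** Let $H$ be a noetherian PI Hopf algebra of finite global dimension. It is affine, by Huang, Tang, Wang and Zhang [HTWZ]. It is a product of prime rings and is finite over its centre, by Wu–Zhang [WZ] and Stafford–Zhang [SZ]; see [AB, Theorem 20]. These results produce no Hopf subalgebra.

To my knowledge, large commutative Hopf subalgebras have been found only for explicit families, or through classifications such as that of the prime case in GK-dimension one and characteristic zero [BZ10, WLD]. Finiteness over a central Hopf subalgebra was posed as a question even for iterated Hopf Ore extensions in positive characteristic [BZ22, Question 3.6]; see also [AB, §1]. If the global dimension is infinite, a noetherian PI Hopf algebra need not be commutative-by-finite [GL], nor finite over its centre [AB].

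**New results.** Let $F$ be a finite subgroup of an affine algebraic group $G$, and let $J\in kF\otimes kF$ be a Drinfeld twist. The Hopf algebra $\mathcal O(G)_J$ is the coalgebra $\mathcal O(G)$ with product
$$a*b=J^{-1}(a_1,b_1)\,a_2b_2\,J(a_3,b_3).$$
The adjoint action of a Hopf algebra on itself is $h\cdot a=h_1aS(h_2)$.

**Theorem A.** *Let $H$ be a noetherian PI Hopf algebra of global dimension $d<\infty$. Then $H$ has a Hopf subalgebra $A$ with the following properties.*

1. *$A\cong\mathcal O(G)_J$ for a smooth affine algebraic group $G$ of dimension $d$ and a twist $J$ of a finite subgroup of $G(k)$.*
2. *$H$ is a finitely generated projective left and right $A$-module. It is even a finite module over $A\cap Z(H)$.*
3. *$A$ is generated as a Hopf algebra by a finite-dimensional left coideal $X$ that is stable under the adjoint action of $H$. The action on $X$ factors through a Hopf quotient of $H$ that is a Drinfeld twist of the group algebra of a finite group.*

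The main step concerns $H_{\rm fin}$, the sum of the finite-dimensional submodules of $H$ under the adjoint action.

**Theorem B.** *For $H$ as in Theorem A, the adjoint action on $H_{\rm fin}$ factors through a finite-dimensional Hopf quotient of $H$.*

**Corollary C.** *Let $H$ be as in Theorem A. Then $H$ is finite over a central Hopf subalgebra if and only if $H=H_{\rm fin}$. This holds whenever $H$ is connected as a coalgebra. In particular, it holds for every iterated Hopf Ore extension of $k$ in positive characteristic.*

**Theorem D.** *Let $\operatorname{char}k=0$.*

1. *There is a pointed noetherian PI Hopf domain of global dimension four that is not finite over any commutative Hopf subalgebra.*
2. *There is a pointed prime affine noetherian Hopf algebra of GK-dimension one that is not commutative-by-finite.*

Part (1) answers the question of Brown and Couto. Part (2) disproves [Liu, Conjecture 7.19].

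**Method.** Tensoring with $H_{\rm fin}$ defines a graph on the generic simple $H$-modules. We show that its components are finite (§4) and that, in characteristic zero, generic tensor products are semisimple (§5). If either statement failed, we could build a "triangular" module algebra $B$ for which $B\#H$ is not a product of prime rings. Finite global dimension rules this out. Theorem B follows, and it yields a symmetric category of Yetter–Drinfeld modules from which we recover $G$.

The use of generic points is in the spirit of Etingof's Galois bimodules [Et]. Lemma 4.1 uses the idea behind Trofimov's work on bounded graph automorphisms [Tr].

## 2. Consequences of finite global dimension

We use the following known results.

**(Q1)** A noetherian PI Hopf algebra is affine [HTWZ] and has bijective antipode [Sk06]. Its injective dimension equals its GK-dimension [WZ], and its global dimension equals the projective dimension of $k$ [LL]. It is projective on both sides over every Hopf subalgebra [Sk21, Corollary 0.2], [HTWZ, Corollary 3.3].

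**(Q2)** Let $R$ be an affine noetherian PI algebra whose simple modules all have the same finite projective dimension. Then $R$ has finite global dimension [Ra]. It is a finite product of prime rings, each finite over its centre, and these centres are affine normal domains [SZ].

**(Q3)** [Sk07, Proposition 3.7 and Theorem 4.2] Let $\Lambda$ be a finite-dimensional comodule algebra over a Hopf algebra that is noetherian or residually finite-dimensional. If some maximal ideal of $\Lambda$ contains no nonzero costable ideal, then $\Lambda$ has no nonzero proper costable ideal. In that case $\Lambda$ is Frobenius, and every left or right relative Hopf module is projective over $\Lambda$.

In §§2–7, $H$ is as in Theorem A and $Z$ is its centre. Every nonzero finite-dimensional module $M$ has projective dimension $d$, since
$$\operatorname{Ext}^d_H(M,H)\cong\operatorname{Ext}^d_H(k,H)^{\dim M}\neq0.$$
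So (Q2) applies. We have $H=H_1\times\dots\times H_r$, where each $H_i$ is prime and finite over a normal affine centre $Z_i$. Each $Z_i$ has dimension $d$ [WZ, SZ]. The same holds for $H_E=H\otimes E$ whenever $E\supseteq k$ is algebraically closed.

**Lemma 2.1.**

1. *Let $w$ be a simple $H$-module and let $B\subseteq\operatorname{End}_k(w)$ be a unital subalgebra stable under the adjoint action. Then $R=B\#H$ is a finite product of prime rings and is finite over its centre.*
2. *A finite-dimensional left $H$-comodule algebra $\Lambda$ with no nonzero proper costable ideal is semisimple.*

*Proof.* Let $P_\bullet\to k$ be a projective resolution over $H$ of length $d$.

(1) If $I$ is a nonzero $H$-stable ideal of $B$, then $Iw=w$. So products of such ideals are nonzero. If every maximal ideal of $B$ contained one, their product would be nilpotent. Hence (Q3) applies to $B$, viewed as a comodule algebra over the residually finite-dimensional Hopf algebra $H^\circ$.

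The algebra $R$ is affine, noetherian and PI. A simple $R$-module $M$ is therefore finite-dimensional, and it is projective over $B$ by (Q3). Thus $M\otimes H\cong R\otimes_BM$ is projective over $R$, and $M\otimes P_\bullet$ is a projective resolution of $M$. Since $R$ is free over $H$, also $\operatorname{pd}_RM\ge\operatorname{pd}_HM=d$. So $\operatorname{pd}_RM=d$, and (Q2) applies.

(2) Let $W$ be a $\Lambda$-module. With the diagonal action, $H\otimes W$ is a relative Hopf module, so it is projective over $\Lambda$. Hence $P_\bullet\otimes W$ is a finite projective resolution of $W$. A Frobenius algebra of finite global dimension is semisimple. ∎

## 3. Generic modules

### 3.1. Basic properties

Fix an algebraically closed field $\Omega\supset k$ of infinite transcendence degree. In §§3–6, modules are finite-dimensional $H_\Omega$-modules unless stated otherwise. The letter $E$ denotes an algebraically closed intermediate field of finite transcendence degree. We write $x\prec M$ if $x$ is a composition factor of $M$.

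A simple module $x$ has a central character $\zeta_x:Z\to\Omega$. Let $k\langle x,y,\dots\rangle$ be the algebraic closure of the field generated by $\zeta_x(Z),\zeta_y(Z),\dots$. Then $k\langle x\rangle$ is the smallest algebraically closed field over which $x$ is defined. In particular $k\langle x^*\rangle=k\langle x\rangle$.

Call $x$ *generic over $E$* if the kernel of $\zeta_x:Z_E\to\Omega$ is a minimal prime. Equivalently, $k\langle x\rangle$ has transcendence degree $d$ and is algebraically independent of $E$ over $k$. "Generic" means generic over $k$. Generic simple modules are *independent* if their fields are algebraically independent over $k$.

If $x$ is generic, then $H\otimes_{Z,\zeta_x}\Omega=\operatorname{End}(x)$, so $x$ is determined by $\zeta_x$. Every module $M$ therefore has a canonical direct summand $M_x$ that contains exactly its composition factors isomorphic to $x$. We call $M_x$ a *primary summand*. It follows that
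$$x\prec M\iff \operatorname{Hom}(x,M)\ne0\iff\operatorname{Hom}(M,x)\ne0.$$

The group $\operatorname{Aut}(\Omega/k)$ acts on isomorphism classes of modules and respects tensor products. Its subgroup $\operatorname{Aut}(\Omega/E)$ has $r$ orbits on the simple modules generic over $E$.

**Lemma 3.1.**

1. *If $M$ is defined over $E$ and $x$ is generic over $E$, then all composition factors of $M\otimes x$ and $x\otimes M$ are generic over $E$.*
2. *For generic $x,z$ we have $z\prec M\otimes x\iff x\prec M^*\otimes z$, and $z\prec x\otimes M\iff x\prec z\otimes M^*$.*
3. *If $x,y$ are independent and $z\prec x\otimes y$, then any two of $x,y,z$ are independent, and $k\langle x,y\rangle=k\langle x,z\rangle=k\langle y,z\rangle$.*

*Proof.* (1) Let $c\in Z_E$ be a non-zero-divisor, and let $Q$ be the quotient ring of $H_E$. The left $H_E$-module $M\otimes_EH_E$ is free, so $c$ acts injectively on it. Hence the image of $\Delta(c)$ in the artinian ring $\operatorname{End}_E(M)\otimes_E Q$ is invertible. Since $x$ is a $Q$-module, $c$ acts invertibly on $M\otimes x$. So no central character occurring in $M\otimes x$ kills a non-zero-divisor of $Z_E$. The argument for $x\otimes M$ is the same.

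Part (2) follows by adjunction. Part (3) follows from (1) by counting transcendence degrees. ∎

**Lemma 3.2.** *Let $w$ be a simple $H_E$-module and $B\subseteq\operatorname{End}_E(w)$ an $H$-stable unital subalgebra. Let all composition factors of $Y$ be generic over $E$. If a sum $M'$ of primary summands of $w\otimes Y$ is stable under $B\otimes1$, then so is the sum of the remaining primary summands.*

*Proof.* The algebra $R=B\#H_E$ acts on $M=w\otimes Y$ by $b\#h\mapsto bh_1\otimes h_2$. Let $N$ be a composition factor of $M$ over $R\otimes_E\Omega$, with annihilator $P$ in $R$. By Lemma 3.1(1), the image of $H_E$ in $R/P$ has GK-dimension $d=\operatorname{GKdim}R$. So $P$ is a minimal prime. By Lemma 2.1(1), $N$ is determined by its central character.

The $R\otimes_E\Omega$-modules $M'$ and $M/M'$ have no common composition factor. They therefore have no common central character, and $M'$ has an $R$-stable complement. This complement must be the sum of the remaining primary summands. ∎

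### 3.2. A graph

With the adjoint action and the coaction $\Delta$, the algebra $H$ is a left Yetter–Drinfeld module over itself. The subspace $H_{\rm fin}$ is a left coideal [KLNY], so it is a union of finite-dimensional Yetter–Drinfeld submodules. It is also a finite $Z$-module.

Fix a finite-dimensional Yetter–Drinfeld submodule $V\ni1$ with $H_{\rm fin}=ZV$. As an $H$-module, $H_{\rm fin}$ is a quotient of a direct sum of copies of $V$. Put $T=V\oplus V^*$. The Yetter–Drinfeld structure gives
$$T\otimes M\cong M\otimes T\quad\text{for every module }M.\tag{1}$$

Call generic simple modules $z,z'$ *adjacent* if $z'\prec T\otimes z$. By Lemma 3.1(2), this defines a locally finite undirected graph, on which $\operatorname{Aut}(\Omega/k)$ acts. Write $[z]$ for the connected component of $z$. All members of a component $\mathcal O$ have the same field $k\langle\mathcal O\rangle$. Put $M_{\mathcal O}=\bigoplus_{z\in\mathcal O}M_z$.

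**Lemma 3.3.**

1. *Any two adjacent vertices are composition factors of a common product $x\otimes y$ with $x,y$ independent. Moreover, for generic $z$, the module $V\otimes z$ embeds in a finite sum of modules $x\otimes x^*\otimes z$ with $x$ independent of $z$.*
2. *Let $x,y$ be independent and $z,z'\prec x\otimes y$. If $k\langle z\rangle=k\langle z'\rangle$, then $z$ and $z'$ are adjacent.*

*Proof.* (1) A nonzero element of $H_E$ acts nontrivially on some simple module generic over $E$. So there are finitely many $x_i$, each independent of $z$, such that
$$V_\Omega\to\bigoplus_i\operatorname{End}(x_i)=\bigoplus_i x_i\otimes x_i^*$$
is injective. This gives the embedding. If $z'\prec V\otimes z$, then $z'\prec x_i\otimes y$ for some $i$ and some $y\prec x_i^*\otimes z$. By Lemma 3.1(2), also $z\prec x_i\otimes y$.

(2) Put $E=k\langle z\rangle$. Since $y\prec x^*\otimes z$, we have $z'\prec\operatorname{End}(x)\otimes z$. By adjunction there is a nonzero map from $M=z'\otimes{}^*z$ to the adjoint module $\operatorname{End}(x)=H_E\otimes_{Z_E}\Omega$.

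The module $M$ is defined over $E$. Since $x$ is generic over $E$, the field $\Omega$ is flat over $Z_E$. Flat base change therefore gives a nonzero map from $M$ to the adjoint module $H_E$. Its image lies in $H_{\rm fin}\otimes E$, so it is a subquotient $N$ of a sum of copies of $V_E$. Adjunction gives a nonzero map $z'\to N\otimes z$. Hence $z'\prec V\otimes z$. ∎

Call a triple of components $(\mathcal O_1,\mathcal O_2,\mathcal O_3)$ a *triangle* if $z\prec x\otimes y$ for some independent $x\in\mathcal O_1$, $y\in\mathcal O_2$ and some $z\in\mathcal O_3$. We record three facts.

**(T1)** *In a triangle, any members of two of the components can be completed by a member of the third so that $z\prec x\otimes y$.* Indeed, $T\otimes x\otimes y\cong x\otimes T\otimes y$ by (1). So if one of $x,y,z$ moves along an edge, the relation can be restored by moving either of the other two along an edge.

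**(T2)** *A group of automorphisms of $\Omega/k$ stabilising two components of a triangle has a finite-index subgroup stabilising all three.* By (T1) and Lemma 3.1(2), there are only finitely many choices for the third component.

**(T3)** *Let $\Gamma_{\mathcal O}$ be the group of permutations of $\mathcal O$ induced by its stabiliser in $\operatorname{Aut}(\Omega/k)$. It has at most $r$ orbits. If $\mathcal O$ is generic over $E$, then every element of $\Gamma_{\mathcal O}$ is induced by an element of $\operatorname{Aut}(\Omega/E)$.* The last statement holds because $k\langle\mathcal O\rangle$ and $E$ are linearly disjoint over $k$.

Now let $a,y$ be generic, and let $\mathcal W,\mathcal W',\mathcal P,\mathcal P'$ be components. Call $(a,y;\mathcal W,\mathcal W',\mathcal P,\mathcal P')$ a *tetrahedron* if $a,y,\mathcal W$ are jointly independent and
$$([a],\mathcal W,\mathcal W'),\quad([a],\mathcal P,\mathcal P'),\quad(\mathcal W,[y],\mathcal P),\quad(\mathcal W',[y],\mathcal P')$$
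are triangles. This depends on $a$ only through $[a]$. It implies that $(a^*,y;\mathcal W',\mathcal W,\mathcal P',\mathcal P)$ is also a tetrahedron.

**Lemma 3.4.** *In a tetrahedron, let $w\in\mathcal W$ and $w'\in\mathcal W'$, and let $Y=Y_y$. Then*
$$\big(a\otimes(w\otimes Y)_{\mathcal P}\big)_{\mathcal P'}=(a\otimes w\otimes Y)_{\mathcal P'}=\big((a\otimes w)_{\mathcal W'}\otimes Y\big)_{\mathcal P'}.$$
*Every module map $a\otimes(w\otimes Y)_{\mathcal P}\to w'\otimes Y$ has image in $(w'\otimes Y)_{\mathcal P'}$.*

*Proof.* Two fields of transcendence degree $2d$, whose compositum has transcendence degree $3d$, meet in transcendence degree at most $d$. Hence
$$\begin{aligned}
k\langle w,y\rangle\cap k\langle a,\mathcal P'\rangle&=k\langle\mathcal P\rangle,\\
k\langle a,w\rangle\cap k\langle y,\mathcal P'\rangle&=k\langle\mathcal W'\rangle,\\
k\langle a,\mathcal P\rangle\cap k\langle w',y\rangle&=k\langle\mathcal P'\rangle.
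\end{aligned}$$
Suppose $x\prec w\otimes y$ and $(a\otimes x)_{\mathcal P'}\ne0$. The first identity gives $k\langle x\rangle=k\langle\mathcal P\rangle$. By (T1), $w\otimes y$ has a composition factor in $\mathcal P$. So $x\in\mathcal P$ by Lemma 3.3(2). This proves the first equality.

In the same way, the second identity proves the second equality. The third shows that, for $x\in\mathcal P$, every common composition factor of $a\otimes x$ and $w'\otimes y$ lies in $\mathcal P'$. This proves the last assertion. ∎

## 4. The components are finite

**Lemma 4.1.** *If a component $\mathcal O$ is infinite, there are a finite-index subgroup $\Gamma\le\Gamma_{\mathcal O}$ and a nonzero homomorphism $\psi:\Gamma\to\mathbb Z$ that vanishes on vertex stabilisers.*

*Proof.* Choose a triangle $(\mathcal O_1,\mathcal O_2,\mathcal O_3)$ with $\mathcal O_1=\mathcal O$. Inside the group of automorphisms of $\Omega/k$ stabilising all three components, let $\mathcal A_1$ be the subgroup fixing $k\langle\mathcal O_2\rangle$ pointwise. Let $\mathcal A_2$ be the subgroup fixing $k\langle\mathcal O_1\rangle$ pointwise. These subgroups are normal, so they commute modulo $\mathcal A_0=\mathcal A_1\cap\mathcal A_2$.

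By (T2) and (T3), each of $\mathcal A_1,\mathcal A_2$ has finitely many orbits on $\mathcal O_3$. By (T1) and Lemma 3.1(2), $\mathcal O_3$ is infinite. Each $\mathcal A_0$-orbit on $\mathcal O_3$ is finite, since it consists of composition factors of a single product $x\otimes y$. So $\Sigma=\mathcal O_3/\mathcal A_0$ is an infinite, connected, locally finite graph. The images $G_1,G_2$ of $\mathcal A_1,\mathcal A_2$ in $\operatorname{Aut}\Sigma$ commute, and each has finitely many orbits.

Let $\Sigma_0$ be a finite set of representatives for the $G_2$-orbits. An element $g\in G_1$ is determined by its restriction to $\Sigma_0$, and its displacement $\sup_v\operatorname{dist}(v,gv)$ is attained on $\Sigma_0$. Thus only finitely many elements of $G_1$ have displacement below a given bound.

Displacement is invariant under conjugation, so $G_1$ has finite conjugacy classes. Its vertex stabilisers are finite, since $\Sigma$ is locally finite. Having finitely many orbits on a connected locally finite graph, $G_1$ is then finitely generated. Its centre therefore has finite index, and its commutator subgroup is finite by Schur's theorem. As $G_1$ is infinite, it maps onto $\mathbb Z$.

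Let $\psi:\mathcal A_1\to\mathbb Z$ be the resulting map. An element fixing $x\in\mathcal O_1$ permutes the composition factors of $x\otimes y$, for $y\in\mathcal O_2$. So its image in $G_1$ has finite order, and $\psi$ kills it. Hence $\psi$ descends to the image $\Gamma$ of $\mathcal A_1$ in $\Gamma_{\mathcal O}$. This image has finite index by (T2) and (T3). ∎

**Proposition 4.2.** *Every component is finite.*

*Proof.* Suppose that a component $\mathcal P'$ is infinite, and take $\Gamma$ and $\psi$ from Lemma 4.1.

We use the real closed field of real Puiseux series in $t^{-1}$, ordered by the sign of the leading coefficient. The degree of a sum of positive elements is the maximum of their degrees. A function $\alpha$ on a component is extended to modules by $\alpha(M)=\sum_z[M:z]\,\alpha(z)$, where $z$ runs over that component.

*Step 1: height functions.* Consider the functions $\alpha'$ on $\mathcal P'$ satisfying
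$$\alpha'(\gamma z)=t^{\psi(\gamma)}\alpha'(z)\qquad(\gamma\in\Gamma).\tag{2}$$
They form a vector space with one coordinate for each $\Gamma$-orbit. The operator $\alpha'\mapsto\alpha'(T\otimes-)$ acts on it by an irreducible matrix with nonnegative entries. The Perron–Frobenius theorem holds over any real closed field, by Tarski's transfer principle. So we can fix an everywhere positive eigenfunction $\alpha'$ satisfying (2).

Since $\psi\ne0$, the function $\deg\alpha'$ takes different values at two adjacent vertices. By Lemma 3.3(1), both are composition factors of some $a\otimes x_*$, with $a,x_*$ independent. Put $\mathcal P=[x_*]$, and define a positive function on $\mathcal P$ by
$$\alpha(x)=\alpha'(a\otimes x).\tag{3}$$
One of the two vertices, say $z_*$, satisfies
$$z_*\prec a\otimes x_*,\qquad\deg\alpha'(z_*)<\deg\alpha(x_*).\tag{4}$$

By (1), $z\mapsto\alpha(a^*\otimes z)$ is another positive eigenfunction on $\mathcal P'$, with the same eigenvalue as $\alpha'$. Its ratio to $\alpha'$ is invariant under the automorphisms that fix $k\langle a\rangle$, stabilise $\mathcal P$ and $\mathcal P'$, and act on $\mathcal P'$ through $\Gamma$. By (T2) and (T3), the ratio takes finitely many values. If it is maximal at a vertex, the eigenvalue equation forces it to be maximal at every neighbour. So it is a constant $\mu>0$:
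$$\alpha(a^*\otimes z)=\mu\,\alpha'(z)\qquad(z\in\mathcal P').\tag{5}$$
Put $m=\deg\mu$.

*Step 2: realising (4).* Choose a component $\mathcal W$ generic over $k\langle a,x_*\rangle$, and a triangle $([a],\mathcal W,\mathcal W')$. We claim:

> $(*)$ Let $w\in\mathcal W$ and $w'\in\mathcal W'$, and let $u:a\otimes w\to w'$ be nonzero. Then there are a simple module $y$ and a module $Y=Y_y$ such that $(a,y;\mathcal W,\mathcal W',\mathcal P,\mathcal P')$ is a tetrahedron and $z_*$ is a composition factor of $(u\otimes1)\big(a\otimes(w\otimes Y)_{x_*}\big)$.

Since $a$ is simple, the map $a\to w'\otimes w^*$ adjoint to $u$ is injective. Tensoring with $x_*$ shows that the composite
$$a\otimes x_*\xrightarrow{\ \rm coev\ }a\otimes w\otimes(w^*\otimes x_*)\xrightarrow{\ u\otimes1\ }w'\otimes(w^*\otimes x_*)$$
is injective. So for some primary summand $Y=(w^*\otimes x_*)_y$, the corresponding map $a\otimes x_*\to w'\otimes Y$ is nonzero on $(a\otimes x_*)_{z_*}$. In particular $x_*\prec w\otimes y$ and $z_*\prec w'\otimes y$. Also $k\langle w,y\rangle=k\langle w,x_*\rangle$, so $a,w,y$ are independent. This proves $(*)$.

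*Step 3: a closed path.* Use $(*)$ to fix one tetrahedron, with module $y$. Define positive functions on $\mathcal W$ and $\mathcal W'$ by
$$\beta(w)=\alpha(w\otimes y),\qquad\beta'(w')=\alpha'(w'\otimes y).$$
By Lemma 3.4, (3) and (5),
$$\beta'(a\otimes w)=\beta(w),\qquad\beta(a^*\otimes w')=\mu\,\beta'(w').$$
Starting from any $v_0\in\mathcal W$, we can therefore choose $v_i'\prec a\otimes v_i$ in $\mathcal W'$ and $v_{i+1}\prec a^*\otimes v_i'$ in $\mathcal W$ with
$$\deg\beta'(v_i')=\deg\beta(v_i),\qquad\deg\beta(v_{i+1})=m+\deg\beta'(v_i').$$

Let $\mathcal A$ be the group of automorphisms that fix $k\langle\mathcal W,y\rangle$ pointwise, stabilise $[a]$, $\mathcal W'$ and $\mathcal P'$, and act on $\mathcal P'$ through $\Gamma$. It fixes $\mathcal W$ and $\mathcal P$ pointwise. By (2), $\beta'(\gamma w')=t^{\psi(\gamma)}\beta'(w')$ for $\gamma\in\mathcal A$.

By (T2) and (T3), $\mathcal A$ has finitely many orbits on $\mathcal W'$. So $\gamma v_j'=v_i'$ for some $\gamma\in\mathcal A$ and some $j\ge i+2$. Comparing degrees gives $\psi(\gamma)=-(j-i)m$. Also $v_i'\prec\gamma a\otimes v_j$. We obtain a closed path
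$$v_{i+1}\xrightarrow{a}v'_{i+1}\xrightarrow{a^*}\cdots\xrightarrow{a^*}v_j\xrightarrow{\gamma a}v_i'\xrightarrow{a^*}v_{i+1}.$$

Rename its vertices $w_0,\dots,w_n=w_0$ and its labels $a_1=a,a_2,\dots,a_n$. Put $(\mathcal P_l,\alpha_l)=(\mathcal P,\alpha)$ for even $l$ and $(\mathcal P',\alpha')$ for odd $l$. Put $c_l=0$, $m$ or $\psi(\gamma)$ at a step labelled $a$, $a^*$ or $\gamma a$ respectively. Then
$$c_1+\dots+c_n=0.$$
By (2), (3) and (5), $\deg\alpha_l(a_l\otimes x)=\deg\alpha_{l-1}(x)+c_l$ for $x\in\mathcal P_{l-1}$. Hence
$$\deg\alpha_l(z)\le\deg\alpha_{l-1}(x)+c_l\qquad(x\in\mathcal P_{l-1},\ z\in\mathcal P_l,\ z\prec a_l\otimes x).\tag{6}$$

*Step 4: the contradiction.* Choose nonzero maps $u_l:a_l\otimes w_{l-1}\to w_l$ defined over $E=k\langle a,\mathcal W\rangle$. Apply $(*)$ again, now to $u_1$, to obtain a module $Y$. Its composition factors are generic over $E$.

Put $M_l=(w_l\otimes Y)_{\mathcal P_l}$. Grade $M_l$ by giving its $z$-primary summand the weight
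$$\deg\alpha_l(z)-(c_1+\dots+c_l).$$
Then $M_n=M_0$ as graded modules. By Lemma 3.4, $u_l\otimes1$ maps $a_l\otimes M_{l-1}$ into $M_l$. By (6), it does not raise weights.

Let $U$ be the image of the module map $a_n\otimes\dots\otimes a_1\to\operatorname{End}_E(w_0)$ obtained by composing the $u_l$. Let $B$ be the $H$-stable algebra generated by $U$. It preserves each $M_0^{\le e}$ and each $M_0^{<e}$. By Lemma 3.2 it preserves their complements too. So *$B$ preserves every weight space of $M_0$.*

Now let $e=\deg\alpha(x_*)$, the weight of $(M_0)_{x_*}$. By $(*)$ and (4), the image of $a_1\otimes(M_0)_{x_*}$ contains a nonzero submodule of weight less than $e$.

Since $w_{l-1}$ is simple, the map $w_{l-1}\to{}^*a_l\otimes w_l$ adjoint to $u_l$ is injective. It remains injective after tensoring with $Y$. So $(u_l\otimes1)(a_l\otimes N)\ne0$ for every nonzero submodule $N\subseteq M_{l-1}$.

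Following the path, we find that $U(M_0)_{x_*}$ contains a nonzero submodule of weight less than $e$. This is a contradiction. ∎

## 5. Semisimplicity in characteristic zero

**Proposition 5.1.** *Let $\operatorname{char}k=0$. If $a$ is simple and $z$ is generic over $k\langle a\rangle$, then $a\otimes z$ is semisimple.*

We use the monodromy filtration $W_\bullet$ of a nilpotent operator $N$ on a finite-dimensional vector space [De80, §1.6]. This increasing filtration has the following properties in characteristic zero.

- It is built from kernels and images of powers of $N$, so maps commuting with $N$ preserve it.
- If $N^{\tau+1}=0$, then $W_\tau$ is the whole space and $W_{\tau-1}=\ker N^\tau$.
- The filtration of $N\otimes1+1\otimes N'$ is the tensor product of the two filtrations.

*Proof.* Extending $k$, we may assume that $a$ is defined over $k$. Let $\tau+1$ be the largest Loewy length of $a\otimes z$ for generic $z$. Suppose that $\tau\ge1$, and let the maximum be attained by $(a\otimes w)_{w'}$.

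Put $E=k\langle w\rangle$. Choose an algebraically closed field $E'$ of transcendence degree $d$, independent of $E$. Let $K$ be the algebraic closure of $EE'$. Put $y=y_1\oplus\dots\oplus y_r$, where $y_i$ is a generic simple $H_i$-module defined over $E'$. Then $H_E$ acts faithfully on $y_K$.

We work in the category $\mathcal N$ of finite-dimensional $H_K$-modules whose composition factors are generic over $E'$. It contains $w$ and $w'$. It is stable under the functors $a\otimes-$, $\ a^*\otimes-$ and $-\otimes y$.

*Step 1: a second action of $K$.* Let $M=M_z\in\mathcal N$ be nonzero. The image $C$ of $Z_K$ in $\operatorname{End}(M)$ is local artinian with residue field $K$. The action of $Z_{E'}$ maps the field $\operatorname{Frac}\zeta_z(Z_{E'})$ into $C$, and $K$ is separable algebraic over this field. By Hensel's lemma, the map extends uniquely to a section $\lambda:K\to C$ of the residue map.

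Through $\lambda$, the algebra $H\otimes_{Z,\zeta_z}K=\operatorname{End}_K(z)$ acts on $M$. So
$$M=z\otimes_KU,$$
where $U$ is a $K$-bimodule. Its left action is $\lambda$ and its right action is the original scalar multiplication. In this way $U\mapsto z\otimes_KU$ is an equivalence from $\mathcal U$ to the $z$-primary modules, where $\mathcal U$ is the category of $E'$-central $K$-bimodules that are finite iterated extensions of $K$. Our three functors are defined over $E'$, so they commute with $-\otimes_KU$.

*Step 2: a nilpotent operator.* The radical filtration of $(a\otimes w)_{w'}$ is obtained by applying products of the commuting operators $c-\zeta_{w'}(c)$, for $c\in Z$. By polarisation, $(c-\zeta_{w'}(c))^\tau\ne0$ on this module for some $c$.

Put $s=\zeta_{w'}(c)\in E$. On each object of $\mathcal N$ or $\mathcal U$ put $N=\lambda(s)-s$. This is a natural nilpotent endomorphism, and
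$$N_{M\otimes_KU}=N_M\otimes1+1\otimes N_U.$$
Let $W_\bullet$ be its monodromy filtration. On objects of $\mathcal N$ it is a filtration by submodules. If $M$ is defined over $E$, so is $N_M$, by the uniqueness in Hensel's lemma.

For simple $z\in\mathcal N$, the operator $N^\tau$ kills $\operatorname{rad}(a\otimes z)$. Therefore
$$a\otimes z=W_\tau(a\otimes z),\qquad\operatorname{rad}(a\otimes z)\subseteq W_{\tau-1}(a\otimes z).\tag{7}$$

We claim that $N$ has the same nilpotency order on $(a\otimes z)_{z'}=z'\otimes_KU$ and on $(a^*\otimes z')_z=z\otimes_KU'$. Adjunction gives isomorphisms
$$\operatorname{Hom}(U_1,U\otimes_KU_2)\cong\operatorname{Hom}(U'\otimes_KU_1,U_2),$$
natural in $U_1,U_2\in\mathcal U$. The difference of the operators induced by $N_{U_1}$ and $N_{U_2}$ is induced by $N_U$ on the left side, and by $-N_{U'}$ on the right side. Taking $(U_1,U_2)=(U,K)$ and $(K,U')$ proves the claim.

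So $N^{\tau+1}=0$ on every $a^*\otimes z$ with $z$ simple, and $N^\tau\ne0$ on $(a^*\otimes w')_w$.

*Step 3: an algebra preserving the filtration.* By Step 2 there are nonzero module maps
$$u:a\otimes w\to w',\qquad u':a^*\otimes w'\to w,$$
defined over $E$, that kill $\ker N^\tau$. Write $u(v):w\to w'$ and $u'(f):w'\to w$ for the operators given by $v\in a$ and $f\in a^*$.

For $M\in\mathcal N$, write each primary summand as $z\otimes_KU_1$. Then (7) and the tensor product rule give
$$a\otimes W_iM\subseteq W_{i+\tau}(a\otimes M).\tag{8}$$

On $(a\otimes w)_{w'}=w'\otimes_KU$, the map $u$ equals $1\otimes\xi$, where $\xi:U\to K$ kills $W_{\tau-1}U$. So $u\otimes1_y$ is the projection onto $(w'\otimes y)\otimes_KU$ followed by $1\otimes\xi$. The tensor product rule gives
$$(u\otimes1)\,W_{i+\tau}(a\otimes w\otimes y)\subseteq W_i(w'\otimes y).\tag{9}$$

By (8) and (9), each $u(v)\otimes1$ preserves the filtrations. The same argument applies to each $u'(f)\otimes1$.

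Let $B\subseteq\operatorname{End}_E(w)$ be the $H$-stable algebra generated by the products $u'(f)u(v)$. Then $R=B\#H_E$ preserves $W_\bullet(w\otimes y)$. Its action on $w\otimes y$ is faithful, because $b\#h\mapsto bh_1\otimes h_2$ embeds $R$ in $\operatorname{End}_E(w)\otimes_EH_E$. The elements of $R$ that strictly lower the filtration therefore form a nilpotent ideal. By Lemma 2.1(1), this ideal is zero.

*Step 4: a nonzero lowering element.* Regard $a\otimes H$ as an $H$-bimodule, with the diagonal left action. Let $D$ be the image of $Z\otimes Z$ in its endomorphism ring. It is finite over the right-hand copy of $Z$.

If $D$ were reduced, then $D\otimes_{Z,\zeta_w}K$ would be reduced, as $w$ is generic and the characteristic is zero. Then $Z$ would act semisimply on $a\otimes w=(a\otimes H)\otimes_Hw$, contrary to $\tau\ge1$. So $D$ has a nonzero nilpotent element $\nu$. Choose
$$0\ne\textstyle\sum_lv_l\otimes h_l\in\nu(a\otimes H).$$

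For simple $z\in\mathcal N$, the map $m\mapsto\sum_lv_l\otimes h_lm$ sends $z$ into $\nu(a\otimes z)\subseteq\operatorname{rad}(a\otimes z)$. By (7) and the tensor product rule, it sends $W_iM$ into $W_{i+\tau-1}(a\otimes M)$ for every $M\in\mathcal N$. By (9), all the elements
$$\textstyle\sum_lu'(f)u(v_l)\#h_l\in R\qquad(f\in a^*)$$
strictly lower the filtration on $w\otimes y$.

They are not all zero. Indeed, $v\mapsto u(v)$ is injective because $a$ is simple, and the operators $u'(f)$ have no common kernel because $w'$ is simple. This contradicts Step 3. ∎

## 6. Proof of Theorem B

We prove a more precise statement.

**Proposition 6.1.** *There are a finite-dimensional Hopf quotient $\pi:H\to\bar H$ and an affine subalgebra $Z_0\subseteq Z$ such that $H$ is finite over $Z_0$, the adjoint action on $H_{\rm fin}$ factors through $\pi$, and*
$$\pi(f_1)\otimes f_2=1\otimes f\qquad(f\in Z_0).\tag{10}$$

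*Proof.* Let $Z'$ consist of the $f\in Z$ for which $x\mapsto\zeta_x(f)$ is constant on each component. We first show that $Z$ is integral over $Z'$.

The components are finite and fall into finitely many $\operatorname{Aut}(\Omega/k)$-orbits. So their sizes have a common multiple $n$. For $f\in Z$ and generic $x$, consider the polynomial
$$\prod_{z\in[x]}(\Theta-\zeta_z(f))^{n/|[x]|}=\sum_jc_j(x)\Theta^j.$$
Each $c_j$ is constant on components and satisfies $c_j(\gamma x)=\gamma c_j(x)$. Thus $c_j(x)$ is purely inseparable over $\operatorname{Frac}\zeta_x(Z)$. In characteristic $p$ we multiply $n$ by a power of $p$, so that in all cases $c_j(x)$ lies in this field.

If $z$ is adjacent to $x$, then $\zeta_z(Z)$ is integral over $\zeta_x(Z)$, because $\operatorname{End}(T)\otimes H$ is a finite $Z$-algebra. Hence $c_j(x)$ is integral over the normal domain $\zeta_x(Z)$, and so lies in it. By equivariance, there is $b_j\in Z$ with $c_j(x)=\zeta_x(b_j)$ for all generic $x$. Then $b_j\in Z'$, and $\sum_jb_jf^j=0$ is a monic equation for $f$.

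Let $f\in Z'$ and let $x$ be generic. The only eigenvalue of $f$ on $V\otimes x$ is $\zeta_x(f)$.

- In characteristic zero, $V\otimes x$ is semisimple, by Lemma 3.3(1) and two applications of Proposition 5.1. So $f$ acts on it as a scalar. Put $Z_0=Z'$.
- In characteristic $p$, choose $p^e\ge\dim(V\otimes x)$ for all generic $x$. Then $f^{p^e}$ acts as a scalar. Put $Z_0=\{f^{p^e}:f\in Z'\}$.

In both cases $H$ is finite over $Z_0$, and $Z_0$ is affine by the Artin–Tate lemma.

The generic simple modules are jointly faithful. So for $f\in Z_0$, the image of $\Delta(f)$ in $\operatorname{End}(V)\otimes H$ is $1\otimes f$. By induction, the same holds with $V^{\otimes i}$ in place of $V$.

Let $\bar H$ be the quotient of $H$ by the biideal $\bigcap_{i\ge0}\operatorname{Ann}V^{\otimes i}$. Then (10) holds. In particular $\pi(f)=\varepsilon(f)$ for $f\in Z_0$, so $\bar H$ is finite-dimensional. A finite-dimensional bialgebra quotient of a Hopf algebra is a Hopf quotient [Ni]. The action on $H_{\rm fin}=ZV$ factors through $\bar H$. ∎

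## 7. Proofs of Theorem A and Corollary C

From now on all vector spaces are over $k$, and $\operatorname{Comod}$ and $\operatorname{Rep}$ denote categories of finite-dimensional objects. The Yetter–Drinfeld braiding is $c(x\otimes y)=x_{-1}\cdot y\otimes x_0$.

### 7.1. A symmetric category

Choose a finite set $\mathcal S\subset Z_0$ such that $H$ is finite over $k[\mathcal S]$. Let $X$ be the left coideal generated by $\mathcal S$. For central $f$, the identity $\Delta(h)\Delta(f)=\Delta(f)\Delta(h)$ gives
$$f_1\otimes h\cdot f_2=S(h_1)f_1h_2\otimes f_2.\tag{11}$$
So $X$ is a finite-dimensional Yetter–Drinfeld submodule of $H_{\rm fin}$.

For $f\in\mathcal S$ and $y\in X$, we have $c(f\otimes y)=y\otimes f$ by (10), and $c(y\otimes f)=f\otimes y$ by centrality. The subspace
$$\{x\in X:c^2(x\otimes y)=x\otimes y\text{ for all }y\in X\}$$
is the kernel of a Yetter–Drinfeld map $X\to X\otimes X\otimes X^*$. It contains $\mathcal S$, so it equals $X$. Hence the category $\mathcal E$ of Yetter–Drinfeld modules generated by $X$ under sums, tensor products, duals and subquotients is *symmetric*.

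Let $A\subseteq H$ be the span of the comodule coefficients of the objects of $\mathcal E$. It is the Hopf subalgebra generated by $X$. Since $A\supseteq\mathcal S$, Theorem A(2) follows from (Q1).

Let $\rho:H\to H_X$ be the quotient by the common annihilator of the objects of $\mathcal E$. It is a Hopf quotient of $\bar H$.

Symmetry says that
$$x_{-1}\cdot y\otimes x_0=y_0\otimes S^{-1}(y_{-1})\cdot x\tag{12}$$
for elements $x,y$ of objects of $\mathcal E$. For coefficients $a=x_{-1}\eta(x_0)$ and $b=y_{-1}\xi(y_0)$, put
$$\mathbf r(a,b)=\xi(a\cdot y)=\eta(S^{-1}(b)\cdot x).$$
The two expressions agree by (12). They show that $\mathbf r$ is a well-defined bilinear form on $A$ that depends only on $\rho(a)$ and $\rho(b)$. It induces the symmetry $c$ on the objects of $\mathcal E$, whose coefficients span $A$. So it is a cotriangular structure on both $A$ and $\rho(A)$.

Equation (12) also shows that the $\rho(A)$-coaction on objects of $\mathcal E$ has the form $x\mapsto R^2\otimes R^1\cdot x$ for a fixed $R\in H_X\otimes H_X$. This $R$ induces $c$, so it is a triangular structure on $H_X$. We obtain a commutative square of symmetric tensor functors
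$$\begin{array}{ccc}
\mathcal E&\longrightarrow&\operatorname{Comod}A\\
\downarrow&&\downarrow\\
\operatorname{Rep}H_X&\longrightarrow&\mathcal D=\operatorname{Comod}\rho(A).
\end{array}\tag{13}$$
Each category is generated by the image of $X$. The two lower ones are finite.

**Lemma 7.1.** *For a suitable choice of $\mathcal S$, the category $\mathcal D$ has a symmetric fibre functor to vector spaces.*

*Proof in characteristic zero.* Any $\mathcal S$ will do. By Deligne's theorem [De02], a symmetric tensor category in which the lengths of tensor powers grow at most exponentially has a super fibre functor. Choose one, $\omega$, on $\mathcal D$.

The right-hand arrow of (13) then becomes restriction $\operatorname{Rep}(\mathcal G,\theta)\to\operatorname{Rep}(\mathcal F,\theta)$. Here $\mathcal G$ is an algebraic supergroup, $\mathcal F$ is a finite subsupergroup, and $\theta\in\mathcal F(k)$ acts by parity. Let $\mathfrak f_1\subseteq\mathfrak g_1$ be the odd parts of their Lie superalgebras.

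We claim that $\mathfrak f_1=\mathfrak g_1$. Let $\Lambda\subseteq\mathcal O(\mathcal G)$ be the algebra of functions invariant under right translation by $\mathcal G_{\rm ev}$. It is isomorphic to the exterior algebra on $\mathfrak g_1^*$ [Ma]. Under left translation it is an algebra in $\operatorname{Rep}(\mathcal G,\theta)$. A proper ideal of $\Lambda$ vanishes at the identity, so a proper $\mathcal G$-stable ideal is zero. By Lemma 2.1(2), the corresponding $H$-comodule algebra is semisimple.

The kernel of restriction $\Lambda\to\mathcal O(\mathcal F)$ is a nilpotent ideal in the category $\mathcal D$. It gives a nilpotent ideal of that comodule algebra, so it is zero. The image lies in the right $\mathcal F_{\rm ev}$-invariants, which have dimension $2^{\dim\mathfrak f_1}$. This proves the claim.

By (10), each $f\in\mathcal S$ defines a morphism $k\to X$ in $\mathcal D$, and hence an $\mathcal F$-invariant vector in $\omega(X)$. These vectors generate $\omega(X)$ as a $\mathcal G$-module. They are even and killed by $\mathfrak g_1$. The same is true of the span of their $\mathcal G_{\rm ev}$-translates, which is therefore a $\mathcal G$-submodule. So $\omega(X)$ is purely even, and hence so is every value of $\omega$.

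*Proof in characteristic $p$.* We use the Frobenius functor $\operatorname{Fr}:\mathcal D\to\mathcal D\boxtimes\operatorname{Ver}_p$ of a finite symmetric tensor category. Etingof and Ostrik [EO] prove that it does not increase Frobenius–Perron dimension. They also prove that the objects whose dimension it preserves form a tensor subcategory admitting a symmetric tensor functor to the Verlinde category $\operatorname{Ver}_p$. In our $\mathcal D$, Frobenius–Perron dimension is vector space dimension.

Let $P(Y)$ be the image of $(Y^{\otimes p})^{S_p}\to(Y^{\otimes p})_{S_p}$. This construction commutes with symmetric tensor functors. It is a subquotient of the component of $\operatorname{Fr}(Y)$ at the unit of $\operatorname{Ver}_p$.

Let $X_j$ be the coideal obtained from $\{f^{p^j}:f\in\mathcal S\}$. Multiplication $X_j^{\otimes p}\to H$ is an $S_p$-invariant Yetter–Drinfeld map, since $(a_1\cdot b)a_2=ab$. The vectors $(f^{p^j})^{\otimes p}$ are $S_p$-invariant. So $X_{j+1}$ is a subquotient of $P(X_j)$, and
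$$\dim X_{j+1}\le\dim P(X_j)\le\operatorname{FPdim}\operatorname{Fr}(X_j)\le\dim X_j.$$

For large $j$ these are equalities. Replace $X$ by such an $X_j$. Then $\mathcal D$ has a symmetric tensor functor $\omega$ to $\operatorname{Ver}_p$. On $\operatorname{Ver}_p$, the functor $P$ is additive and kills every simple object except the unit, because their $p$-th symmetric powers vanish. Since $\dim P(X)=\dim X$, the object $\omega(X)$ is a multiple of the unit. So $\omega$ takes values in vector spaces. ∎

### 7.2. Proof of Theorem A

By Lemma 7.1 and Tannaka duality, (13) is a square of restriction functors for affine group schemes of finite type. Write
$$\operatorname{Comod}A=\operatorname{Rep}G,\qquad\operatorname{Rep}H_X=\operatorname{Rep}\Phi,\qquad\mathcal D=\operatorname{Rep}F,$$
where $\Phi$ and $F\subseteq G$ are finite.

In characteristic zero these group schemes are reduced. In characteristic $p$, the functor $P$ is now the usual Frobenius twist, so the $e$-th Frobenius kernels act trivially on $X_e$. For large $e$, the quotients of $G$, $\Phi$ and $F$ by these kernels are reduced. Replace each category in (13) by the subcategory generated by $X_e$, and replace $X$, $A$ and $H_X$ accordingly. We may then assume that $G$, $\Phi$ and $F$ are reduced.

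The forgetful functor on $\operatorname{Comod}A$ factors as
$$\operatorname{Rep}G\to\operatorname{Rep}F\to\operatorname{Vec}.$$
The second arrow is a fibre functor, not necessarily symmetric, so it is given by a twist $J\in kF\otimes kF$. Reconstruction gives $A\cong\mathcal O(G)_J$. Twisting does not change products of subcoalgebras, so
$$\dim G=\operatorname{GKdim}A=\operatorname{GKdim}H=d.$$
This proves (1). Part (2) was shown in §7.1. Finally, $\operatorname{Rep}H_X\simeq\operatorname{Rep}\Phi$ shows that $H_X$ is a twist of $k\Phi$. This proves (3). ∎

### 7.3. Proof of Corollary C

If $H$ acts trivially on $X$, the Yetter–Drinfeld condition reads $hx_{-1}\otimes x_0=x_{-1}h\otimes x_0$. In that case $A$ is central.

Suppose $H=H_{\rm fin}$. Any $b$ with $\pi(b_1)\otimes b_2=1\otimes b$ is central, since $bh=(b_1\cdot h)b_2=hb$. So (10) and coassociativity give $\Delta(Z_0)\subseteq Z\otimes H$. By (11), $H$ acts trivially on $X$, and $A$ is central.

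Conversely, if $H$ is finite over a central Hopf subalgebra $C$, the adjoint action factors through the finite-dimensional algebra $H/C^+H$.

Suppose $H$ is connected. Then so is its quotient $H_X$. A twist of the group algebra of a finite group is cosemisimple in every characteristic [AEGN]. So $H_X=k$, and $A$ is central.

Iterated Hopf Ore extensions of $k$ are connected, noetherian and of finite global dimension. In positive characteristic they are PI [BZ22]. ∎

## 8. Proof of Theorem D

**(1)** Let $q\ne1$ be a root of unity and let $G=(\mathbb G_a\rtimes\mathbb G_m)^2$. Then $\mathcal O(G)=k[x_1,x_2,g_1^{\pm1},g_2^{\pm1}]$, where $g_i$ is grouplike and $\Delta x_i=x_i\otimes1+g_i\otimes x_i$.

Apply the standard multiparameter twist by a bicharacter of $\langle g_1,g_2\rangle$ with values in the powers of $q$. This gives a pointed Hopf algebra $H$ with relations
$$g_1g_2=g_2g_1,\quad g_ix_i=x_ig_i,\quad g_1x_2=qx_2g_1,\quad g_2x_1=q^{-1}x_1g_2,\quad x_1x_2=qx_2x_1.$$
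It is a localised quantum affine space at a root of unity. So it is a noetherian PI domain of global dimension four.

Twisting preserves Hopf subalgebras and their growth. A Hopf subalgebra over which $H$ is finite therefore corresponds to a quotient $G/N$ with $N$ finite and normal. Since $G$ is connected with trivial centre, $N=1$. So the only such Hopf subalgebra is $H$ itself, which is not commutative.

**(2)** Let $\Gamma=(\langle g_1\rangle\times\langle g_2\rangle)\rtimes\langle s\rangle$ be the dihedral group of order eight, where the three generators have order two and $sg_1s=g_2$. It acts on
$$U=k\langle y_1,y_2\rangle/(y_1^2,y_2^2)$$
as follows: $g_i$ negates $y_i$ and fixes the other generator, and $s$ interchanges the generators. Then $H=U\#k\Gamma$ is a pointed Hopf algebra with group of grouplikes $\Gamma$ and
$$\Delta y_i=y_i\otimes1+g_i\otimes y_i.$$
Put
$$g=g_1g_2,\qquad c=y_1y_2+y_2y_1,\qquad x=y_1y_2-y_2y_1.$$
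The algebra $U$ is free on $1,y_1,y_2,y_1y_2$ over each of $k[c]$ and $k[x]$. The element $c^2$ is central in $H$. So $H$ is affine and noetherian of GK-dimension one.

*$H$ is prime.* Sending $y_1\mapsto e_{12}$ and $y_2\mapsto ce_{21}$ identifies $U'=U\otimes_{k[c]}k(c)$ with $M_2(k(c))$. On $U'$, the element $g$ acts as conjugation by $x/c=\operatorname{diag}(1,-1)$, and $s$ acts as conjugation by $y_1+y_2$.

So $gx/c$ and $s(y_1+y_2)$ centralise $U'$. They anticommute, and their squares are $1$ and $c$. Hence $U'\#k\langle g,s\rangle$ is the tensor product of $U'$ and a quaternion algebra, and it is central simple over $k(c)$.

The remaining generator $g_1$ acts nontrivially on its centre, by $c\mapsto-c$. So the index-two crossed product $U'\#k\Gamma$ is simple. It is a central localisation of $H$ containing $H$, so $H$ is prime.

*$H$ has no nonzero primitive element.* The element $x$ is normal, commutes with $g$, and satisfies $\Delta x=x\otimes1+g\otimes x$. So $H/xH$ is a finite-dimensional Hopf algebra. As $H$ is free over the left coideal subalgebra $k[x]$, the right coinvariants of $H\to H/xH$ are exactly $k[x]$ [Ta].

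In characteristic zero, a primitive element maps to zero in $H/xH$. It is therefore coinvariant and lies in $k[x]$. But
$$\Delta(x^n)=\sum_i\binom ni x^ig^{n-i}\otimes x^{n-i}$$
and $g\ne1$, so $k[x]$ contains no nonzero primitive element.

*Conclusion.* Suppose $H$ is finite over a normal commutative Hopf subalgebra $A$. Then $A$ is affine, reduced and of dimension one. Since $H$ is prime, $A$ is a domain [BC, Proposition 5.6(5)]. So $A$ is $\mathcal O(\mathbb G_a)$ or $\mathcal O(\mathbb G_m)$. The first has a nonzero primitive element, and the second has infinitely many grouplike elements. Both are impossible in $H$. ∎
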